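\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\x}{\vec x}
\newcommand{\y}{\vec y}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Db}{\mathsf{D}^{\mathrm b}}
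\DeclareMathOperator{\MF}{\mathsf{MF}}
\DeclareMathOperator{\coh}{\mathsf{coh}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Torus actions of complexity one]{An insertion and reduction approach to torus actions of complexity one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14F08, 14L30, 14M25, 18G80}
\keywords{Exceptional collection, torus action, Cox ring, matrix factorization, invertible polynomial}

\begin{abstract}
We prove that a smooth projective variety with a torus action of complexity one has a full exceptional collection if and only if it is rational. This extends Kawamata's theorem on toric varieties. It also answers, in complexity one, the question whether a torus action with finitely many fixed points forces a full exceptional collection to exist.

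The proof lowers the exponents in the equations of the Cox ring by inserting new variables, and glues exceptional collections along the resulting decompositions. It applies as well to smooth projective arrangement varieties of any complexity, and to the hypersurface stack of every invertible polynomial.
\end{abstract}

\maketitle

\section{Introduction}

Let $\kk$ be an algebraically closed field of characteristic zero. The \emph{complexity} of an effective action of a torus $T$ on a variety $X$ is the number $\dim X-\dim T$. Normal varieties of complexity zero are toric, and their Cox rings are polynomial rings. For a rational projective variety of complexity one, Hausen and S\"u\ss\ \cite{HS} showed that the Cox ring is defined by trinomials
$$\alpha f_i+\beta f_j+\gamma f_k,$$
where $f_1,\dots,f_r$ are monomials in disjoint sets of variables. When each $f_i$ is a power of one variable, these are the equations of a weighted projective line.

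If $X$ is smooth and projective and $T$ has finitely many fixed points, then $X$ is paved by affine spaces \cite{BB}. It is a folklore problem whether this has a counterpart in the derived category.

\begin{question}\label{question}
Let $X$ be a smooth projective variety with a torus action that has finitely many fixed points. Does $\Db(\coh X)$ have a full exceptional collection?
\end{question}

The answer is positive in complexity zero by Kawamata \cite{Ka}. It is also positive for flag varieties, see \cite{Kap,SK}. In complexity one, the case of surfaces follows from Orlov's blow-up formula \cite{O1}; their exceptional sequences are studied in \cite{HI}. To our knowledge, the case of arbitrary dimension was open. Kawamata's proof runs the minimal model program, and uses that all varieties which occur are coarse spaces of smooth stacks. This fails in complexity one, because the Cox ring is singular.

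Our main result settles Question \ref{question} in complexity one, in a sharper form.

\begin{theorem}[Corollary \ref{complexity one}]\label{Thm A}
Let $X$ be a smooth projective variety with a torus action of complexity one. Then $\Db(\coh X)$ has a full exceptional collection if and only if $X$ is rational. In particular, it has one if there are finitely many fixed points.
\end{theorem}

The strategy comes from Weng's study of the Brieskorn--Pham singularities $\sum X_i^{p_i}$ in \cite{W}, which builds on work of Chen and Ruan. There, insertion and reduction functors lower one exponent and give a recollement whose outer terms are again of Brieskorn--Pham type. Exceptional sequences are then glued by induction. Those functors rely on the maximal grading of a sum of pure powers, so they are not available for a Cox ring. We replace them by the insertion of a new variable, followed by a variation of GIT quotient; Example \ref{BP} compares the two constructions. This gives the following general statement, in which the monomials may share variables and the linear subspace is arbitrary.

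\begin{theorem}[Theorem \ref{linear sections}]\label{Thm B}
Let $\mathcal Y$ be the toric Deligne--Mumford stack obtained as a GIT quotient of $\A^n$ by a diagonalizable group at a generic stability parameter. Let $f_1,\dots,f_r$ be monomials of the same degree such that $f_2/f_1,\dots,f_r/f_1$ is part of a basis of the lattice of invariant Laurent monomials. Let $\mathcal X\subset\mathcal Y$ be a smooth proper complete intersection of linear combinations of the $f_i$. Then $\Db(\coh\mathcal X)$ has a full exceptional collection.
\end{theorem}

Theorem \ref{Thm B} covers all smooth projective arrangement varieties (Theorem \ref{arrangement}). It also covers the hypersurface stack of every invertible polynomial (Corollary \ref{invertible}). For the latter, a full exceptional collection was known for sums of powers \cite{IU,HIMO}, and follows from \cite{FKK1,O2} in the Fano and Calabi--Yau cases.

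The induction takes place in a class of Landau--Ginzburg models, which we call \emph{linear models}. Their potentials have the form $\sum u_if_i$, with linear forms $u_i$ and monomials $f_i$. Their critical loci need not be proper, and so the statement we prove concerns direct factors.

\begin{theorem}[Theorem \ref{main}]\label{Thm C}
Every proper direct factor of the factorization category of a linear model has a full exceptional collection.
\end{theorem}

Several ingredients of the proof are due to others. The wall-crossing theorem is that of Ballard--Favero--Katzarkov \cite{BFK2}, see also \cite{Se,HL}. They reprove Kawamata's theorem by moving the stability parameter in the direction of the canonical class, as we do. The closest earlier argument is that of Favero--Kaplan--Kelly \cite{FKK1}, who add one variable to an invertible polynomial and cross one wall. As in \cite{FK}, they check that the partial compactifications involved contain no new critical points. The new point here is to allow such points, and to follow only a direct factor of the category. This lets us insert any variable for which the potential stays regular.

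We do not show that our collections are strong. For general actions of higher complexity, Question \ref{question} is not answered here.

Section \ref{sec: prelim} collects what we need on gluing, factorizations and wall crossing. In Section \ref{sec: insertion}, we define linear models and construct the insertion and the reduction. Theorem \ref{Thm C} is proved in Section \ref{sec: gluing}, and Theorems \ref{Thm A} and \ref{Thm B} are deduced in Section \ref{sec: torus}. Section \ref{sec: examples} treats Brieskorn--Pham singularities and invertible polynomials, and shows that the hypotheses are needed.

\section{Direct factors and factorization categories}\label{sec: prelim}

In this section, we recall the tools used later and prove two lemmas on direct factors. All triangulated categories are $\kk$-linear and idempotent complete.

\subsection{Gluing exceptional collections}
A triangulated category is \emph{proper} if $\bigoplus_{i}\Hom(E,F[i])$ is finite dimensional for all objects $E$ and $F$. A thick subcategory $\cS$ of $\cT$ is a \emph{direct factor} if there is a thick subcategory $\cS'$ such that $\Hom(\cS,\cS')=0=\Hom(\cS',\cS)$ and every object of $\cT$ has the form $E\oplus E'$ with $E\in\cS$ and $E'\in\cS'$. We then write $\cT=\cS\oplus\cS'$. The projection $\cT\to\cS$ is a triangle functor.

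A \emph{full exceptional collection} amounts to a semiorthogonal decomposition into finitely many copies of $\Db(\operatorname{\mathsf{mod}}\kk)$. The zero category has the empty collection. We consider the following condition on $\cT$.
\begin{itemize}
\item[(E)] Every proper direct factor of $\cT$ has a full exceptional collection.
\end{itemize}

\begin{lemma}\label{gluing}
Let $\cT=\langle\cT_1,\dots,\cT_s\rangle$ be a semiorthogonal decomposition. If every $\cT_j$ satisfies {\rm (E)}, then so does $\cT$.
\end{lemma}
\begin{proof}
Let $\cT=\cS\oplus\cS'$ with $\cS$ proper. Since $\cT_j$ is thick, we have $\cT_j=(\cT_j\cap\cS)\oplus(\cT_j\cap\cS')$. Hence $\cT_j\cap\cS$ has a full exceptional collection. Every object of $\cS$ has a filtration with factors in the $\cT_j$. Projecting it to $\cS$ shows that $\cS=\langle\cT_1\cap\cS,\dots,\cT_s\cap\cS\rangle$. Now concatenate the collections.
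\end{proof}

\subsection{Factorization categories}
Let $\LL$ be a finitely generated abelian group and $G=\Spec\kk[\LL]$. Let $V$ be a finite dimensional representation of $G$, so that $\kk[V]$ is an $\LL$-graded polynomial ring. Fix $\chi\in\LL$ of infinite order and $W\in\kk[V]_\chi$. We allow $W=0$.

Let $O\subset V$ be a $G$-stable open subset. A \emph{factorization} on $O$ is a pair of maps $E^0\to E^1\to E^0(\chi)$ of $G$-equivariant coherent sheaves whose composites in both orders are $W$. We denote by $\MF^{\LL}(O,W)$, or by $\MF(O)$, the idempotent completion of the absolute derived category of factorizations. Its morphism spaces are written $\Hom_O$. An object \emph{vanishes} on a $G$-stable open subset if its restriction is zero. For a homogeneous polynomial $g$, put $O_g=O\cap\{g\neq0\}$.

We use the following standard facts; see \cite[Section 3]{BFK1}, \cite[Section 2]{BFK2} and \cite{EP,Sh}.
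\begin{itemize}
\item[(F1)] There is an isomorphism of functors $[2]\simeq(\chi)$.
\item[(F2)] For a $G$-stable open cover $O=O_1\cup O_2$, there is a long exact sequence
$$\cdots\to\Hom_O(E,F)\to\bigoplus_{i=1,2}\Hom_{O_i}(E,F)\to\Hom_{O_1\cap O_2}(E,F)\to\cdots.$$
In particular, an object vanishing on $O_1$ and on $O_2$ is zero.
\item[(F3)] We have $\Hom_{O_g}(E,F)=\varinjlim_k\Hom_O(E,F(k\deg g))$. In particular, $E$ vanishes on $O_g$ if and only if $g^k\colon E\to E(k\deg g)$ is zero for some $k$.
\item[(F4)] For $O\subset O'$, every object of $\MF(O)$ is a direct summand of the restriction of an object of $\MF(O')$.
\item[(F5)] Every object vanishes outside the critical locus of $W$.
\item[(F6)] Let $y$ be a homogeneous coordinate without zeros on $O$, whose degree $\y$ has infinite order modulo $\chi$. Then restriction gives an equivalence
$$\MF^{\LL}(O,W)\simeq\MF^{\LL/\Z\y}(O\cap\{y=1\},W|_{y=1}).$$
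\end{itemize}
For (F2) and (F3), recall that morphisms between locally free factorizations are computed by the invariant \v{C}ech complex of their sheaf Hom. The statements are natural in $E$ and $F$, so they pass to direct summands. Fact (F4) comes from extending coherent sheaves. Fact (F5) holds because the partial derivatives of $W$ are locally null-homotopic. In (F6), the two quotient stacks are isomorphic.

\begin{lemma}\label{extension}
Let $O\subset O'$ be $G$-stable open subsets of $V$, and let $\cS$ be a direct factor of $\MF(O)$. Assume that each object of $\cS$ vanishes outside some $G$-stable subset of $O$ which is closed in $O'$. Then $\cS$ is equivalent to a direct factor of $\MF(O')$.
\end{lemma}
\begin{proof}
Write $j^*$ for restriction to $O$, and $\MF(O)=\cS\oplus\cS'$. Let $\cU\subset\MF(O')$ be the thick subcategory of objects that vanish outside some $G$-stable set $C\subset O$ which is closed in $O'$. Applying (F2) to $O'=O\cup(O'\setminus C)$, we get
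\begin{equation}\label{excision}
\Hom_{O'}(P,F)\simeq\Hom_O(j^*P,j^*F),\quad\Hom_{O'}(F,P)\simeq\Hom_O(j^*F,j^*P)
\end{equation}
for all $P\in\cU$ and $F\in\MF(O')$. Thus $j^*$ identifies $\cU$ with a thick subcategory of $\MF(O)$.

\emph{Step 1}: We show that $\cS\subset j^*\cU$. Let $E\in\cS$ vanish outside a set $C$ as above. Choose homogeneous polynomials $g_1,\dots,g_s$ whose common zero set in $O'$ is $C$. By (F3), after passing to powers we may assume that they act as zero on $E$. Let $\mathsf K$ be their Koszul complex. Taking the cones of the $g_i$ one at a time, we see that $E\otimes\mathsf K$ is a direct sum of shifts and twists of $E$, one of which is $E$ itself.

By (F4), $E$ is a summand of some $j^*F$, and hence of $j^*(F\otimes\mathsf K)$. The object $F\otimes\mathsf K$ vanishes on every $O'_{g_i}$, so it lies in $\cU$.

\emph{Step 2}: Put
$$\widetilde\cS=\{P\in\cU\mid j^*P\in\cS\},\qquad\widetilde\cS'=\{F\in\MF(O')\mid j^*F\in\cS'\}.$$
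Then $\widetilde\cS\simeq\cS$ by Step 1, and the two subcategories are mutually orthogonal by \eqref{excision}. For $F\in\MF(O')$, write $j^*F=j^*P\oplus E'$ with $P\in\widetilde\cS$ and $E'\in\cS'$. By \eqref{excision}, the inclusion and the projection lift to maps $P\to F\to P$ whose composite is the identity. Thus $F=P\oplus F'$ with $j^*F'\simeq E'$. This shows that $\MF(O')=\widetilde\cS\oplus\widetilde\cS'$.
\end{proof}

\subsection{Wall crossing}
Put $G_0=\Ker\chi$ and $\Theta=(\LL/\Z\chi)\otimes\R$. Choose homogeneous coordinates on $V$. The images of their degrees in $\Theta$ are called the \emph{weights}. Let $\kappa\in\Theta$ be the sum of the weights of all coordinates.

For $\theta\in\Theta$, the \emph{semistable locus} $V^\theta$ consists of the points for which $\theta$ lies in the cone spanned by the weights of the nonzero coordinates. Let $\mathcal H$ be the finite set of proper subspaces of $\Theta$ spanned by sets of weights. We call $\theta$ \emph{generic} if it lies in no member of $\mathcal H$. The connected components of the set of generic points are the \emph{chambers}.

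For generic $\theta$, the set $V^\theta$ depends only on the chamber. The group $G_0$ acts on it with finite stabilizers, and the geometric quotient $V^\theta/G_0$ is projective over $\Spec\kk[V]^{G_0}$. In particular, this quotient is separated.

A \emph{cocharacter} will mean a homomorphism $\lambda\colon\LL\to\Z$ with $\lambda(\chi)=0$. We also view it as a linear form on $\Theta$. The definition of $V^\theta$ gives the following.
\begin{itemize}
\item[(HM)] If $\lambda(\theta)<0$, then every point of $V^\theta$ has a nonzero coordinate on whose weight $\lambda$ is negative.
\end{itemize}

\begin{theorem}[{\cite[Theorem 3.5.2]{BFK2}}]\label{wall}
Let $\theta_0$ lie in exactly one member $H$ of $\mathcal H$, and assume that $H$ is a hyperplane. Let $\lambda\colon\LL\to\Z$ be a surjective cocharacter which vanishes on $H$, and assume that $\lambda(\kappa)>0$. Let $\theta_+$ and $\theta_-$ be sufficiently close to $\theta_0$, with $\lambda(\theta_+)>0>\lambda(\theta_-)$. Then $\MF^{\LL}(V^{\theta_+},W)$ has a semiorthogonal decomposition into one copy of $\MF^{\LL}(V^{\theta_-},W)$ and $\lambda(\kappa)$ copies of
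$$\MF^{\Ker\lambda}\bigl((V^\lambda)^{\theta_0},W|_{V^\lambda}\bigr).$$
Here $V^\lambda$ is the fixed subspace of the one-parameter subgroup given by $\lambda$.
\end{theorem}

To match this with \cite{BFK2}, note that $V^{\theta_\pm}$ consists of the points of $V^{\theta_0}$ with a nonzero coordinate on whose weight $\pm\lambda$ is positive. Thus we have an elementary wall crossing with fixed locus $(V^\lambda)^{\theta_0}$. The other components in \cite{BFK2} are categories of factorizations on this locus with a fixed $\lambda$-weight. Since $\lambda$ is surjective, a twist identifies each of them with the displayed category. Finally, semiorthogonal decompositions extend to idempotent completions. Empty loci contribute the zero category.

\section{Insertion and reduction for linear models}\label{sec: insertion}

In this section, we introduce the class of models in which the induction runs, together with two operations on it. Insertion adds a variable and keeps the dimension. Reduction splits off models of smaller dimension.

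\subsection{Linear models}
Let $V=\A^n\times U$. We assume that the coordinates $x_1,\dots,x_n$ of $\A^n$ are homogeneous of degrees $\x_1,\dots,\x_n$, and that all linear forms on $U$ have the same degree $\x_0$. Put $A=\{0,1,\dots,n\}$ if $U\neq0$, and $A=\{1,\dots,n\}$ if $U=0$. Write $q_a\in\Theta$ for the image of $\x_a$. Define
$$M=\Bigl\{(c_a)\in\Z^A\Bigm|\sum_{a}c_a\x_a\in\Z\chi\Bigr\},\qquad N=\Hom(M,\Z).$$
For $a\in A$, the \emph{ray} $v_a\in N$ is the map that takes the $a$-th entry.

Consider a potential
$$W=\sum_{i=1}^ru_if_i,\qquad r\ge0,$$
where $u_i$ is a nonzero linear form on $U$, $f_i$ is a monomial in $x_1,\dots,x_n$, and $u_if_i$ has degree $\chi$. Let $m_i\in M$ be the exponent vector of the $i$-th term. Thus $v_0(m_i)=1$, and $v_a(m_i)$ is the exponent of $x_a$ in $f_i$ for $a\neq0$.

\begin{definition}\label{model}
These data, together with a generic $\theta\in\Theta$, form a \emph{linear model} $\cM$ if
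\begin{itemize}
\item[(P)] there are $e_1,\dots,e_r\in N$ with $e_i(m_j)=\delta_{ij}$.
\end{itemize}
Equivalently, $m_1,\dots,m_r$ is part of a basis of $M$. We put
$$\MF(\cM)=\MF^{\LL}(V^\theta,W),\qquad\dim\cM=\dim V-\dim\Theta.$$
The model is \emph{normalized} if the following conditions hold.
\begin{itemize}
\item[(N1)] The forms $u_1,\dots,u_r$ span the dual space of $U$.
\item[(N2)] The group $\LL$ is generated by $\chi$ and the $\x_a$.
\item[(N3)] All rays $v_a$ are nonzero.
\end{itemize}
\end{definition}

If $V^\theta\neq\emptyset$, then the weights span $\Theta$, and so $\dim\cM\ge0$.

\begin{lemma}\label{normalize}
Let $\cM$ be a linear model with $V^\theta\neq\emptyset$. Then there is a normalized linear model $\cM'$ of the same dimension such that $\MF(\cM)$ is a finite direct sum of copies of $\MF(\cM')$.
\end{lemma}
\begin{proof}
We arrange the three conditions in turn.

(N1) Write $U=U'\oplus U''$ with $U''=\bigcap_i\Ker u_i$. Replace $U$ by $U'$, and add coordinates of $U''$ to the list of the $x_a$. This changes neither $V^\theta$ nor $W$. Adding up the entries that come from $U$ gives a homomorphism from the new lattice $M$ to the old one, and it preserves the $m_i$. Pulling back the $e_i$ shows that (P) still holds.

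(N2) Let $\LL_1$ be the subgroup generated by $\chi$ and the $\x_a$. It has finite index, since the weights span $\Theta$. The finite subgroup of $G$ dual to $\LL/\LL_1$ acts trivially on $V$ and lies in $G_0$. Hence $\MF^{\LL}(V^\theta,W)$ is a direct sum indexed by the characters of this subgroup. A twist identifies each summand with $\MF^{\LL_1}(V^\theta,W)$. Passing to $\LL_1$ changes neither $M$ nor $\Theta$.

(N3) Suppose that $v_a=0$. If $U\neq0$, then $r\ge1$ by (N1) and $v_0(m_1)=1$. Hence $a\neq0$, and $x_a$ does not occur in $W$. The linear relations among the weights $q_b$ are spanned by $M$, so $q_a$ is not in the span of the others. Since $\theta$ is generic and $V^\theta\neq\emptyset$, the coefficient of $q_a$ in $\theta$ is positive. Thus $x_a$ has no zeros on $V^\theta$.

By (F6) we may set $x_a=1$ and pass to $\LL/\Z\x_a$. The image of $\theta$ in $\Theta/\R q_a$ is generic, and its semistable locus is $V^\theta\cap\{x_a=1\}$. The dimension, the lattice $M$, the $m_i$ and the remaining rays are unchanged, and (N1) and (N2) still hold. We repeat this for each zero ray.
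\end{proof}

Let $\cM$ be normalized, and let $(\epsilon_a)_{a\in A}$ be the standard basis of the dual of $\Z^A$. By (N2) we have $\LL/\Z\chi=\Z^A/M$. Therefore
\begin{equation}\label{relations}
\{\text{cocharacters}\}=\Bigl\{\sum_a\lambda_a\epsilon_a\Bigm|\lambda_a\in\Z,\ \sum_a\lambda_av_a=0\Bigr\},
\end{equation}
where $\lambda_a=\lambda(\x_a)$.

\subsection{Insertion}

\begin{proposition}\label{insertion}
Let $\cM$ be a normalized linear model. Let $v\in N$ be nonzero, with $v(m_i)\ge0$ for all $i$. Then there is a normalized linear model $\cM'$ on $V'=V\times\A^1$, with new coordinate $y$ and potential
$$W'=\sum_{i=1}^ru_if_i\,y^{v(m_i)},$$
such that the following assertions hold.
\begin{itemize}
\item[(a)] $\cM'$ has the same dimension as $\cM$, the same lattice $M$ and the same vectors $m_i$. Its rays are those of $\cM$ together with $v$.
\item[(b)] If $\MF(\cM')$ satisfies {\rm (E)}, then so does $\MF(\cM)$.
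\end{itemize}
\end{proposition}

We say that $\cM'$ is obtained by \emph{inserting} $v$.

\begin{proof}
\emph{Step 1}: The grading. For $m\in M$, write the degree of $m$ as $\rho(m)\chi$. By (N2), $\LL$ is the quotient of $\Z^A\oplus\Z\chi$ by the elements $m-\rho(m)\chi$. Define
$$\LL'=(\Z^A\oplus\Z\y\oplus\Z\chi)\big/\{m+v(m)\y-\rho(m)\chi\mid m\in M\},$$
and give $y$ the degree $\y$. Then $\LL'/\Z\y=\LL$, and $W'$ has degree $\chi$. The new lattice is $\{(m,v(m))\mid m\in M\}$, which we identify with $M$. In particular, $\y$ has infinite order modulo $\chi$. So its weight $q_y$ is nonzero, and $\Theta'/\R q_y=\Theta$. This gives (a), (P) and (N1)--(N3).

\emph{Step 2}: The stability parameter. Choose a lift $\tilde\theta\in\Theta'$ of $\theta$. Suppose that $\theta$ lies in the cone spanned by $\{q_a\mid a\in S\}$ for some $S\subset A$. Since $\theta$ is generic, it is a positive combination of a basis of $\Theta$ chosen from this set. For $t\gg0$, the point $\tilde\theta+tq_y$ is then a positive combination of the corresponding weights in $\Theta'$ and $q_y$, which together form a basis of $\Theta'$.

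Take $t$ large enough for all such $S$, and take a generic $\theta'$ close to $\tilde\theta+tq_y$. Then $\theta'$ still lies in all these cones, and its image in $\Theta$ lies in the chamber of $\theta$. Hence, for $O'=(V')^{\theta'}$, we have
$$O:=O'\cap\{y\neq0\}=V^\theta\times\{y\neq0\}.$$
By (F6), $\MF(O)\simeq\MF(\cM)$. Moreover, $V^\theta/G_0=O/G_0'$ is an open subset of the separated variety $O'/G_0'$.

\emph{Step 3}: We prove (b). Let $\cS$ be a proper direct factor of $\MF(\cM)$, and let $E\in\cS$. By (F1), multiplication defines a homomorphism of graded rings
$$\kk[V]^{G_0}=\bigoplus_{c\in\Z}\kk[V]_{c\chi}\longrightarrow\bigoplus_{c\in\Z}\Hom(E,E[2c]).$$
Its kernel $\mathfrak a$ is a homogeneous ideal of finite codimension. Let $C\subset V^\theta$ be the zero set of $\mathfrak a$. It is $G$-stable, and $E$ vanishes outside $C$ by (F2) and (F3).

The quotient $C/G_0$ is projective over the finite scheme $\Spec(\kk[V]^{G_0}/\mathfrak a)$. So it is complete, and hence closed in $O'/G_0'$. Thus the $G'$-stable subset of $O$ corresponding to $C$ is closed in $O'$. By Lemma \ref{extension}, $\cS$ is equivalent to a direct factor of $\MF(\cM')$, and (b) follows.
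\end{proof}

\subsection{Reduction}

\begin{proposition}\label{reduction}
Let $\cM$ be a normalized linear model. There is a finite union of proper subspaces of $\Theta$ with the following property. If $\theta$ lies outside it and $t\gg0$, then $\MF(\cM)$ has a semiorthogonal decomposition into $\MF(V^{\theta-t\kappa})$ and finitely many categories $\MF(\cM'')$, where each $\cM''$ is a linear model with $\dim\cM''<\dim\cM$.
\end{proposition}
\begin{proof}
Consider the subspaces $D$ of codimension at least two that are members of $\mathcal H$ or intersections of two members. We exclude the subspaces $D+\R\kappa$. Then the half-line $\{\theta-t\kappa\mid t\ge0\}$ has finitely many nongeneric points $\theta_0$. Each of them lies in exactly one $H\in\mathcal H$, and $H$ is a hyperplane.

Since $\theta\notin H$, we have $\kappa\notin H$. Let $\lambda$ be the surjective cocharacter which vanishes on $H$ and has $\lambda(\kappa)>0$. As $t$ increases, $\lambda(\theta-t\kappa)$ passes from positive to negative values. So Theorem \ref{wall} applies at each $\theta_0$, always in the same direction. It remains to show that
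$$\cM''=(\Ker\lambda,\ \chi,\ V^\lambda,\ W|_{V^\lambda},\ \theta_0)$$
is a linear model of smaller dimension.

The space $V^\lambda$ is the product of a coordinate subspace of $\A^n$ with either $U$ or $0$. The restriction of $W$ is the sum of some of the terms $u_if_i$. The lattice of $\cM''$ consists of the elements of $M$ supported on $\{a\mid\lambda_a=0\}$, and restricting the $e_i$ to it gives (P). The point $\theta_0$ is generic in $H$, because it lies in no other member of $\mathcal H$.

Finally, by \eqref{relations} and (N3), at least two of the $\lambda_a$ are nonzero. Hence
\[\dim\cM''\le(\dim V-2)-(\dim\Theta-1)<\dim\cM.\qedhere\]
\end{proof}

\section{Exceptional collections via gluing}\label{sec: gluing}

In this section, we choose the inserted rays so that the term $\MF(V^{\theta-t\kappa})$ in Proposition \ref{reduction} is zero.

\begin{theorem}\label{main}
For every linear model $\cM$, the category $\MF(\cM)$ satisfies {\rm (E)}.
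\end{theorem}
\begin{proof}
We use induction on $\dim\cM$. There is nothing to prove if $V^\theta=\emptyset$, and this covers the negative dimensions. By Lemmas \ref{gluing} and \ref{normalize}, we may assume that $\cM$ is normalized. If $M=0$, then $V=0$ by (N3) and $\LL=\Z\chi$ by (N2). In this case $\MF(\cM)\simeq\Db(\operatorname{\mathsf{mod}}\kk)$, which satisfies (E). So let $M\neq0$.

By Proposition \ref{insertion}, we may insert finitely many rays. We may then move $\theta$ within its chamber, so as to avoid any given finite set of proper subspaces. By Proposition \ref{reduction}, Lemma \ref{gluing} and the induction hypothesis, it suffices to arrange that
$$\MF(V^{\eta})=0\quad\text{for }\eta=\theta-t\kappa,\ t\gg0.$$
By (P) we have $r\le\rank M$, so there are two cases.

\emph{Case 1}: $r<\rank M$. Choose a nonzero $h\in N$ with $h(m_i)=0$ for all $i$. Insert $h$ and $-h$, and let $a$ and $b$ be the indices of the new variables. By \eqref{relations}, $\lambda=\epsilon_a+\epsilon_b$ is a cocharacter. It is nonnegative on all weights, and $\lambda(\kappa)=2$. Thus $\lambda(\eta)<0$, and $V^\eta=\emptyset$ by (HM).

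\emph{Case 2}: $r=\rank M$. Then $r\ge1$ and $U\neq0$. The $m_i$ form a basis of $M$, and the $e_i$ form the dual basis. Insert $e_1,\dots,e_r$. Then each of the sets
$$A_i=\{a\in A\setminus\{0\}\mid v_a=e_i\}$$
is nonempty. For any choice of indices $a_i\in A_i$, and for $a\in A\setminus\{a_1,\dots,a_r\}$, put
$$\lambda^a=\sum_{i=1}^rv_a(m_i)\,\epsilon_{a_i}-\epsilon_a.$$
Since $v_a=\sum_iv_a(m_i)e_i$, this is a nonzero cocharacter. It is negative on $q_a$ and nonnegative on all other weights. There are finitely many choices of the $a_i$, so we may assume that none of these cocharacters vanishes on $\theta$. We now fix $a_i\in A_i$ so that
\begin{equation}\label{choice}
(\epsilon_{a_i}-\epsilon_a)(\theta)<0\quad\text{for all }a\in A_i\setminus\{a_i\}.
\end{equation}
To do so, take any $b\in A_i$ and let $a_i$ minimize $(\epsilon_a-\epsilon_b)(\theta)$ over $a\in A_i$. Write $y_i=x_{a_i}$.

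Let $a\notin\{0,a_1,\dots,a_r\}$. The integers $v_a(m_i)$ are nonnegative, and they are not all zero by (N3). Hence
$$\lambda^a(\kappa)=\sum_{i=1}^rv_a(m_i)-1\ge0.$$
If this number is positive, then $\lambda^a(\eta)<0$. If it is zero, then $a\in A_i$ for some $i$, and $\lambda^a(\eta)=\lambda^a(\theta)<0$ by \eqref{choice}. In both cases, (HM) shows that $x_a$ has no zeros on $V^\eta$. The variable $y_i$ occurs only in the $i$-th term of $W$, and with exponent one. Therefore
$$W=\sum_{i=1}^ru_i\,y_i\,g_i,$$
where the $g_i$ are monomials in the remaining $x_a$ and have no zeros on $V^\eta$.

Suppose that $z\in V^\eta$ is a critical point of $W$. Differentiating with respect to $y_i$ gives $u_i(z)=0$ for all $i$. By (N1), the $U$-component of $z$ is zero, and so $\lambda^0(\eta)\ge0$ by (HM). On the other hand, (N1) gives
$$\lambda^0(\kappa)=r-\dim U\ge0.$$
Since $t\gg0$, it follows that $r=\dim U$ and $\lambda^0(\eta)=\lambda^0(\theta)>0$. Now $u_1,\dots,u_r$ are coordinates on $U$. Differentiating with respect to them gives $y_i(z)=0$ for all $i$. This contradicts (HM) for the cocharacter $-\lambda^0$.

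Thus $W$ has no critical points on $V^\eta$, and $\MF(V^\eta)=0$ by (F5).
\end{proof}

\section{Torus actions of complexity one}\label{sec: torus}

In this section, we pass from linear models to derived categories of coherent sheaves.

\subsection{Proof of Theorem \ref{Thm B}}
Let $\kk[x_1,\dots,x_n]$ be graded by a finitely generated abelian group $K$, with homogeneous variables, and put $\Gamma=\Spec\kk[K]$. Let $M_0\subset\Z^n$ be the kernel of the degree map. We fix a generic $\theta\in K\otimes\R$. Here genericity and the set $(\A^n)^\theta$ are defined as before, using $\LL=K\oplus\Z\chi$.

Let $f_1,\dots,f_r$ be monomials of a common degree $\mu$, with exponent vectors $\mathbf a_1,\dots,\mathbf a_r$. They define a morphism $f\colon\A^n\to\A^r$. For a linear subspace $\Lambda\subset\A^r$, we consider the scheme
$$\widehat X=f^{-1}(\Lambda)\cap(\A^n)^\theta.$$

\begin{theorem}\label{linear sections}
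Assume that the following conditions hold.
\begin{itemize}
\item[(a)] The vectors $\mathbf a_2-\mathbf a_1,\dots,\mathbf a_r-\mathbf a_1$ are part of a basis of $M_0$.
\item[(b)] $\widehat X$ is smooth of pure codimension $r-\dim\Lambda$.
\item[(c)] The quotient $\widehat X/\Gamma$ is complete.
\end{itemize}
Then $\Db(\coh[\widehat X/\Gamma])$ has a full exceptional collection.
\end{theorem}
\begin{proof}
Let $U\subset\kk^r$ be the annihilator of $\Lambda$, and let $u_i$ be the restriction of the $i$-th coordinate to $U$. Give the linear forms on $U$ the degree $\chi-\mu$. Put $V=\A^n\times U$ and $W=\sum_iu_if_i$, omitting the terms with $u_i=0$. Here $G_0=\Gamma$. After a small perturbation, which does not change $(\A^n)^\theta$, the parameter $\theta$ is generic for $V$.

We check (P). There is nothing to check if $U=0$. Otherwise $M$ consists of the pairs $(c,\mathbf a)\in\Z\oplus\Z^n$ with $\deg\mathbf a=c\mu$. The isomorphism
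$$M\to\Z\oplus M_0,\qquad(c,\mathbf a)\mapsto(c,\mathbf a-c\,\mathbf a_1),$$
sends $(1,\mathbf a_i)$ to $(1,\mathbf a_i-\mathbf a_1)$. By (a), these vectors are part of a basis. Hence we have a linear model $\cM$.

Put $O=(\A^n)^\theta\times U$, which is an open subset of $V^\theta$. By (b), $\widehat X$ is the zero scheme of a regular section of an equivariant vector bundle on $(\A^n)^\theta$. The space $O$ is the total space of the dual bundle, $W$ is the function induced by the section, and the factor $\Gm$ of $G=\Gamma\times\Gm$ scales the fibres. In this situation, derived Kn\"orrer periodicity \cite{Is,Sh,Hi} gives an equivalence
$$\Db(\coh[\widehat X/\Gamma])\simeq\MF^{\LL}(O,W).$$
This category is proper, since $[\widehat X/\Gamma]$ is a smooth proper Deligne--Mumford stack.

By (b), the critical locus of $W$ in $O$ is $\widehat X\times\{0\}$. By (c) and the separatedness of $V^\theta/\Gamma$, it is closed in $V^\theta$. By (F5) and Lemma \ref{extension}, $\MF(O)$ is equivalent to a direct factor of $\MF(\cM)$. The assertion now follows from Theorem \ref{main}.
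\end{proof}

\subsection{Proof of Theorem \ref{Thm A}}
Let $X$ be a smooth projective rational variety with an effective action of a torus $T$.

\begin{definition}\label{def arrangement}
We call $X$ an \emph{arrangement variety} if $\kk(X)^T=\kk(\PP^c)$ and the Cox ring of $X$ has a $\Pic X$-graded presentation
$$\kk[x_1,\dots,x_n]\Big/\Bigl(\sum_ic_if_i\Bigm|(c_i)\in\kk^r,\ \sum_ic_i\ell_i=0\Bigr)$$
with homogeneous variables and with the following properties.
\begin{itemize}
\item The $\ell_1,\dots,\ell_r$ are nonzero, pairwise nonproportional linear forms on $\kk^{c+1}$, and they span its dual.
\item The $f_i$ are nonconstant monomials of the same degree in disjoint sets of variables.
\item We have $f_i/f_j=\ell_i/\ell_j$ in $\kk(X)$ for all $i$ and $j$.
\end{itemize}
\end{definition}

For hyperplanes in general position, such varieties are studied in \cite{HHW}. We do not assume general position. The description of the Cox ring by Hausen and S\"u\ss\ can be stated as follows; see also \cite[Section 4.4]{ADHL}.

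\begin{theorem}[{\cite[Theorems 1.2 and 1.3]{HS}}]\label{HS}
If the action has complexity one, then $X$ is an arrangement variety with $c=1$.
\end{theorem}

\begin{theorem}\label{arrangement}
For every smooth projective arrangement variety $X$, the category $\Db(\coh X)$ has a full exceptional collection.
\end{theorem}
\begin{proof}
Put $K=\Pic X$, and let $\Lambda$ be the image of $(\ell_1,\dots,\ell_r)\colon\kk^{c+1}\to\kk^r$. Then the spectrum of the Cox ring is $f^{-1}(\Lambda)$. The ample cone is open, so it contains a generic rational point $\theta$. Since $X$ is smooth, the semistable locus $\widehat X$ of an ample class is a $\Gamma$-torsor over $X$, see \cite{HK,ADHL}. Hence $\widehat X$ is smooth and $[\widehat X/\Gamma]=X$.

The morphism $f$ is flat, because the $f_i$ are nonconstant monomials in disjoint sets of variables. Thus conditions (b) and (c) of Theorem \ref{linear sections} hold.

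It remains to check (a). The vectors $\mathbf a_i-\mathbf a_1$ with $i\ge2$ are linearly independent, so it suffices to show that they span a saturated sublattice of $M_0$. Suppose that
$$d\,\mathbf a=\sum_{i\ge2}c_i(\mathbf a_i-\mathbf a_1)\quad\text{with }\mathbf a\in M_0,\ d\ge1,\ c_i\in\Z.$$
The Laurent monomial $g=x^{\mathbf a}$ has degree zero, so it is a nonzero rational function on $X$. The function $g^d=\prod_i(\ell_i/\ell_1)^{c_i}$ is $T$-invariant. Since $T$ is connected, $g$ itself is $T$-invariant, that is, $g\in\kk(\PP^c)$. Taking the order of $g^d$ along the hyperplane $\ell_i=0$ shows that $d$ divides $c_i$ for every $i\ge2$. This proves (a), and Theorem \ref{linear sections} applies.
\end{proof}

\begin{corollary}\label{complexity one}
Let $X$ be a smooth projective variety with a torus action of complexity one. Then the following conditions are equivalent.
\begin{itemize}
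\item[(a)] $\Db(\coh X)$ has a full exceptional collection.
\item[(b)] $H^0(X,\Omega^1_X)=0$.
\item[(c)] $X$ is rational.
\end{itemize}
They hold if the action has finitely many fixed points.
\end{corollary}
\begin{proof}
If (a) holds, then the Hochschild homology of $X$ is concentrated in degree zero. The Hochschild--Kostant--Rosenberg theorem then gives (b). The variety $X$ is birational to $C\times T$, where $C$ is the smooth projective curve with function field $\kk(X)^T$. Condition (b) forces $C\simeq\PP^1$, and so implies (c). By Theorems \ref{HS} and \ref{arrangement}, (c) implies (a).

If there are finitely many fixed points, then $X$ contains an open affine space \cite{BB}, and (c) holds.
\end{proof}

\section{Examples and applications}\label{sec: examples}

\subsection{Brieskorn--Pham singularities}
We first explain how a single insertion lowers an exponent.

\begin{example}\label{BP}
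Denote by $\mathcal B(p_1,\dots,p_n)$ the maximally graded factorization category of $\sum_iX_i^{p_i}$. This is the stable category of graded Cohen--Macaulay modules studied in \cite{W}. Let $n\ge2$ and $2\le q<p_n$, and put $g=\gcd(p_n,q)$. Consider
$$W'=X_1^{p_1}+\dots+X_{n-1}^{p_{n-1}}+X_n^{p_n}Y^q$$
with its maximal grading. Then $\dim\Theta=1$, and the only wall is given by the cocharacter with $\lambda(\y)=p_n/g$ and $\lambda(\x_n)=-q/g$.

The two semistable loci are $\{Y\neq0\}$ and $\{X_n\neq0\}$. By (F6), their categories are $\mathcal B(p_1,\dots,p_n)$ and $\mathcal B(p_1,\dots,p_{n-1},q)$. We have $\lambda(\kappa)=(p_n-q)/g$, and the subgroup generated by $\x_1,\dots,\x_{n-1}$ has index $g$ in $\Ker\lambda$. So Theorem \ref{wall} decomposes $\mathcal B(p_1,\dots,p_n)$ into $\mathcal B(p_1,\dots,p_{n-1},q)$ and $p_n-q$ copies of $\mathcal B(p_1,\dots,p_{n-1})$.

In the recollement of \cite{W}, the place of these $p_n-q$ copies is taken by the single term $\mathcal B(p_1,\dots,p_{n-1},p_n-q+1)$. Case 2 in the proof of Theorem \ref{main} performs the analogous step with $q=1$, for all monomials at once.
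\end{example}

\subsection{Invertible polynomials}
Let $w=f_1+\dots+f_n$ be an invertible polynomial in $n\ge2$ variables. Thus the exponent vectors $\mathbf a_i$ are linearly independent, $w$ is homogeneous for some positive weights, and the origin is its only critical point. Its maximal grading group is
$$K=\Z^n/\langle\mathbf a_i-\mathbf a_1\mid2\le i\le n\rangle,$$
and its hypersurface stack is $\mathcal Z_w=[(\{w=0\}\setminus\{0\})/\Gamma]$.

\begin{corollary}\label{invertible}
For every invertible polynomial $w$, the category $\Db(\coh\mathcal Z_w)$ has a full exceptional collection.
\end{corollary}
\begin{proof}
Here $K\otimes\R=\R$, and all weights are positive. Apply Theorem \ref{linear sections} with $\theta>0$ and $\Lambda=\{\sum_iz_i=0\}$. Condition (a) holds by the definition of $K$. Conditions (b) and (c) hold because the singularity is isolated and the weights are positive.
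\end{proof}

In general such a collection cannot consist of line bundles \cite{FKK2}.

\begin{remark}
The linear model used here has $\dim U=1$ and $W=uw$. For $\theta<0$, its semistable locus is $\{u\neq0\}$, and its category is the maximally graded factorization category of $w$. So Theorem \ref{main} also recovers the existence of the full exceptional collections of \cite{FKK1}.
\end{remark}

\subsection{The hypotheses}

\begin{example}
(1) Condition (a) of Theorem \ref{linear sections} cannot be weakened to linear independence. The Fermat cubic in $\PP^2$ satisfies all the other conditions, but an elliptic curve has no exceptional object. Here the vectors $\mathbf a_i-\mathbf a_1$ span a sublattice of index $9$ in $M_0$.

(2) In complexity two, rationality is not sufficient. Let $\Gm$ act nontrivially on $\PP^3$, fixing a plane pointwise, and blow up a smooth cubic curve in that plane. The result is a rational threefold with an action of complexity two and with $h^{2,1}=1$. Hence it has no full exceptional collection.
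\end{example}

\end{document}
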